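\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypo}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\sL}{\mathscr L}
\newcommand{\bB}{\mathbf B}
\newcommand{\bS}{\mathbf S}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sp}{Sp}

\title{Logarithmic decay for damped hypoelliptic equations:\\ the sharp regularity threshold}
\author{Claude}
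\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study damped wave, Schr\"odinger and plate equations associated with a H\"ormander sum of squares on a compact manifold. Laurent and L\'eautaud proved logarithmic decay of the energy for analytic coefficients. We determine how much regularity is needed. Suppose that the derivatives of order $p$ of the coefficients are bounded by $C^{p+1}p!\,\ell(p)^p$ near the undamped region. If $\int^\infty \frac{dr}{r\sqrt{\ell(r)}}=\infty$, a condition strictly weaker than quasi-analyticity, then the energy decays at an explicit rate. For waves, this rate is $\log(t)^{-1/k_b}$ in the analytic case, where $k_b$ is the length of the brackets needed in the undamped region only. It is $\log(t)^{-1/k_b+o(1)}$ if $\ell(r)\simeq(\log r)^\sigma$ with $\sigma<2$. Conversely, whenever the integral converges, we construct a contact sub-Laplacian of this regularity with an eigenfunction vanishing on an open set, so that decay fails. In particular, decay fails in general for smooth coefficients.
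\end{abstract}

\section{Introduction and statements}
\subsection{Damped hypoelliptic equations with non-analytic coefficients}

Let $\M$ be a compact connected real-analytic manifold of dimension $d$, without boundary, carrying a smooth positive density. Let $X_1,\dots,X_m$ be smooth real vector fields and set
\[
\sL=\sum_{i=1}^m X_i^*X_i ,
\]
where adjoints are taken in $L^2=L^2(\M)$. For a nonnegative $b\in L^\infty(\M)$, we study the equations
\begin{align}
(\pa_t^2+\sL+b\pa_t)u&=0,\label{wave}\\
(i\pa_t+\sL+ib)u&=0,\label{schro}\\
(\pa_t^2+\sL^2+b\pa_t)u&=0.\label{plate}
\end{align}
They dissipate, respectively, $E(u)=\frac12(\sum_i\|X_iu\|^2+\|\pa_tu\|^2)$, the norm $\|u\|=\|u\|_{L^2}$, and $E_P(u)=\frac12(\|\sL u\|^2+\|\pa_tu\|^2)$. The following condition is in force throughout.

\begin{hypo}\label{h:bracket}
At each $x\in\M$, the iterated brackets of the $X_i$ span $T_x\M$. We write $k(x)$ for the least integer such that brackets of length at most $k(x)$ suffice, and $k=\max_\M k(x)$.
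\end{hypo}

Then $\sL$ is selfadjoint with compact resolvent. With $\cH^s=D((1+\sL)^{s/2})$, the three equations are generated by
\[
\A=\begin{pmatrix}0&1\\-\sL&-b\end{pmatrix}\ \text{on }\cH^1\times L^2,\qquad
\A_S=i\sL-b\ \text{on }L^2,\qquad
\A_P=\begin{pmatrix}0&1\\-\sL^2&-b\end{pmatrix}\ \text{on }\cH^2\times L^2 .
\]
Laurent and L\'eautaud \cite[Theorem 1.1]{LL21} proved that if the density and the $X_i$ are analytic, and $b$ is bounded below by a positive constant on some nonempty open set, then $E(u(t))^{1/2}=O(\log(t)^{-j/k})$ for data in $D(\A^j)$. They point out that without analyticity, even the unique continuation property underlying this result is poorly understood. Our purpose is to replace analyticity by an optimal condition.

We call \emph{weight} a continuous nondecreasing function $\ell:[0,\infty)\to[1,\infty)$ such that $\ell=1$ on $[0,1]$ and $\ell(r)/r$ is nonincreasing. A smooth function $f$ belongs to the Denjoy--Carleman class $C^\ell$ if, locally in analytic charts,
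\[
|\pa^\alpha f|\le C^{|\alpha|+1}\,|\alpha|!\;\ell(|\alpha|)^{|\alpha|}\quad\text{for all }\alpha .
\]
The weight $\ell=1$ gives the analytic functions. The class $C^\ell$ is quasi-analytic exactly when $\int_1^\infty\frac{dr}{r\ell(r)}=\infty$. The model weights are $\ell_\sigma(r)=(1+\sigma^{-1}\log r)^\sigma$ for $r\geq1$, with $\sigma>0$. The class $C^{\ell_\sigma}$ contains cutoff functions as soon as $\sigma>1$.

Let $\omega_b$ be the open set of points near which $b$ is essentially bounded below by a positive constant, and let
\[
k_b=\max_{x\in\M\setminus\omega_b}k(x)\le k\qquad(k_b=1\text{ if }\omega_b=\M).
\]

\begin{hypo}\label{h:reg}
The set $\omega_b$ is nonempty. In a neighborhood of $\M\setminus\omega_b$, the density and the $X_i$ are of class $C^\ell$, for a weight satisfying
\begin{equation}\label{div}
\int_1^\infty\frac{dr}{r\sqrt{\ell(r)}}=\infty .
\end{equation}
\end{hypo}

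Under \eqref{div}, the function $\Theta(r)=\int_1^r\frac{d\rho}{\rho\sqrt{\ell(\rho)}}$ maps $(0,\infty)$ bijectively onto $\R$. Our rates are expressed through the flow
\[
\Gamma_a(r)=\Theta^{-1}(\Theta(r)+a),\qquad a\in\R,\ r>0 .
\]
For fixed $a$, we have $\Gamma_a(r)\to\infty$ as $r\to\infty$.

\begin{theorem}[Decay of damped waves]\label{t:decay}
Under Assumptions \ref{h:bracket} and \ref{h:reg}, every finite energy solution of \eqref{wave} satisfies $E(u(t))\to0$. There are $a>0$ and constants $C_j$ such that, for all $j\ge1$ and all data $(u_0,u_1)\in D(\A^j)$,
\begin{equation}\label{rate}
E(u(t))^{\frac12}\le\frac{C_j}{\Gamma_{-a}\big(\log(t+2)\big)^{j/k_b}}\,\|\A^j(u_0,u_1)\|_{\cH^1\times L^2},\qquad t\ge0 .
\end{equation}
\end{theorem}

For the model weights and large $t$, the factor in \eqref{rate} is bounded by a constant times
\[
\begin{array}{ll}
\log(t)^{-j/k_b}&\text{if }\ell=1,\\[2pt]
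\log(t)^{-j/k_b}\exp\big(Cj(\log\log t)^{\sigma/2}\big)&\text{if }\ell=\ell_\sigma,\ 0<\sigma<2,\\[2pt]
\log(t)^{-\gamma j/k_b},\ \text{with }\gamma=e^{-a/2},&\text{if }\ell=\ell_2 .
\end{array}
\]
The second line follows from $\Gamma_{-a}(r)\ge re^{-a\sqrt{\ell(r)}}$, and the other two from computing $\Theta$.

The first line contains \cite[Theorem 1.1]{LL21}, and improves its exponent whenever $k_b<k$. For instance, $k_b=1$ for $-\pa_{x_1}^2-(\sin x_1)^{2(k-1)}\pa_{x_2}^2$ on the torus if $\omega_b$ contains $\{\sin x_1=0\}$. The other two lines include classes which are not quasi-analytic, where no theorem of Holmgren type is available.

Theorem \ref{t:decay} comes from the following resolvent bound.

\begin{theorem}[Resolvent of damped waves]\label{t:res}
Under Assumptions \ref{h:bracket} and \ref{h:reg}, we have $\Sp(\A)\cap i\R=\{0\}$, and there is $a>0$ such that $\|(is-\A)^{-1}\|\le\exp\Gamma_a(|s|^{k_b})$ for all real $s$ with $|s|\ge1$.
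\end{theorem}

The two other equations behave in the same way.

\begin{theorem}[Decay for Schr\"odinger and plate equations]\label{t:SP}
Under Assumptions \ref{h:bracket} and \ref{h:reg}, there are $a>0$ and constants $C_j$ such that the solutions of \eqref{schro} with data $u_0\in D(\A_S^j)$, and of \eqref{plate} with data $U_0\in D(\A_P^j)$, satisfy respectively
\[
\|u(t)\|\le\frac{C_j\|\A_S^ju_0\|}{\Gamma_{-a}(\log(t+2))^{2j/k_b}},\qquad
E_P(u(t))^{\frac12}\le\frac{C_j\|\A_P^jU_0\|_{\cH^2\times L^2}}{\Gamma_{-a}(\log(t+2))^{2j/k_b}},\qquad t\ge0 .
\]
\end{theorem}

If the damping meets the elliptic region, the set $\omega_b$ may be empty. This extension uses the argument of Burq and Moyano \cite{BM} for the Riemannian case.

\begin{corollary}[Rough damping]\label{c:rough}
Suppose that Assumption \ref{h:bracket} holds, that the density and the $X_i$ are $C^\ell$ on $\M$ with \eqref{div}, and that $\{x: b(x)>0,\ k(x)=1\}$ has positive measure. Then the conclusions of Theorems \ref{t:decay}, \ref{t:res} and \ref{t:SP} hold with $k$ in place of $k_b$.
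\end{corollary}

For an analytic operator which is elliptic at one point, such as a Grushin operator, this covers every nonzero $b\geq0$.

Finally, condition \eqref{div} cannot be weakened. Let $\M_H$ be the compact quotient of $\R_x\times(\R/2\pi\Z)^2_{y,z}$ by the map $(x,y,z)\mapsto(x+1,y,z+y)$. We equip it with the Lebesgue density and the Heisenberg fields $X=\pa_x$, $Y=\pa_y+x\pa_z$.

\begin{theorem}[Undamped modes]\label{t:counter}
Let $\ell$ be a weight for which the integral in \eqref{div} converges, and let $0<r_0<1/2$. There are $C^\ell$ vector fields $X_1,X_2$ on $\M_H$, arbitrarily close to $X,Y$ in $C^\infty$ and spanning the same contact distribution, such that $\sL=X_1^*X_1+X_2^*X_2$ has a smooth eigenfunction $\varphi\neq0$, with positive eigenvalue, supported in $\{|x|\le r_0\}$.

Consequently, if $b=0$ on $\{|x|\le r_0\}$, each of \eqref{wave}, \eqref{schro} and \eqref{plate} has a smooth time-periodic solution of constant nonzero energy.
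\end{theorem}

Thus decay holds for all operators of class $C^\ell$, and all dampings with $\omega_b\ne\emptyset$, \emph{if and only if} \eqref{div} holds. For $\ell_\sigma$, this means $\sigma\le2$. Taking $\sigma=3$ gives a counterexample lying in every Gevrey class of order $s>1$. We do not claim that the rate \eqref{rate} is optimal when $\ell$ is unbounded. For $\ell=1$, it is attained by the Grushin examples of \cite[Proposition 1.6]{LL21}, in which $k_b=k$.

\medskip
Let us compare with earlier work. For elliptic operators, logarithmic decay with smooth coefficients goes back to Lebeau \cite{Le96}. For analytic sums of squares, unique continuation is due to Bony \cite{Bo69}, and its quantitative form to Laurent and L\'eautaud \cite{LL19,LL22}. The memoir \cite{LL22} also treats certain partially analytic operators of Grushin type. Faster decay holds in particular geometries, see for instance \cite{AS}.

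Outside the analytic class, Watanabe \cite{Wa82} proved unique continuation for smooth coefficients in dimension two. Qualitative Holmgren theorems in quasi-analytic classes are given in \cite{Fu,FNRS}. For Schr\"odinger evolution operators, \cite{FLL} allows lower order terms which are Gevrey in time. In the negative direction, Bahouri \cite{Ba86} showed that local unique continuation may fail for $\sL+V$, with a suitable smooth potential $V$. In Theorem \ref{t:counter} there is no potential, and the solution is a global eigenfunction. Its proof glues modes of increasing frequency, as in the constructions of Pli\'s, Miller and Filonov \cite{Pl63,Mi74,Fi01} for elliptic equations with H\"older coefficients. To our knowledge, the threshold \eqref{div} has not appeared before.

\subsection{From propagation of low frequencies to damped waves}

The positive results are obtained in three steps. The first is a local stability estimate, which needs no bracket condition. Here $(t,y)\in\R\times\R^n$ are space variables, and $\Pi_\mu$ is the Fourier projector onto $\{|D_y|\le\mu\}$.

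\begin{proposition}\label{p:local}
Assume \eqref{div}. Let $Y_1,\dots,Y_{q-1}$ be real vector fields and $c_1,\dots,c_{q-1}$ real functions, all of class $C^\ell$ on an open set $\Omega\subset\R^{1+n}$, with $\sum_j(Y_jt)^2>0$ on $\Omega$. Set
\[
P_\lambda=\sum_j(Y_j^2+c_jY_j)+\lambda^2 .
\]
Given a compact set $K\subset\Omega$ and $T<T'$, there are $a,\mu_0>0$ such that
\[
\|\Pi_\mu v\|_{L^2(t<T)}\le e^{\Gamma_a(\mu)}\|P_\lambda v\|_{L^2(t<T')}+e^{-\mu}\|v\|_{H^2(\R^{1+n})}
\]
for all $\lambda\ge0$, all $\mu\ge\max(\lambda,\mu_0)$ and all smooth $v$ supported in $K$.
\end{proposition}

Combining a Carleman weight with a frequency filter is an idea of Tataru \cite{Ta95}. Propagating only the low frequencies, and using subellipticity once at the end, is the strategy of \cite{LL19,LL22}. The new point is the source of the square root in \eqref{div}, which we describe informally. For $C^\ell$ coefficients, frequencies above $R\simeq N\ell(N)$ can be discarded with an error $e^{-cN}$. For a real sum of squares restricted to frequencies below $R$, a Carleman weight $\phi(t)$ only needs $\phi''\gg R$, whereas a Holmgren argument needs $|\phi'|\gg R$. A weight of total variation $N$ therefore crosses a layer of width $\sqrt{N/R}\simeq\ell(N)^{-1/2}$, instead of $\ell(N)^{-1}$. Each layer divides $N$ by a constant, and \eqref{div} says that the widths have an infinite sum.

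In the second step, we apply Proposition \ref{p:local} along horizontal curves.

\begin{theorem}\label{t:obs}
Under Assumptions \ref{h:bracket} and \ref{h:reg}, there is $a>0$ such that, for all $\lambda\ge0$ and $u\in\cH^2$,
\begin{equation}\label{obs}
\|u\|\le\mathsf G(\lambda)\big(\|\sqrt b\,u\|+\|(\sL-\lambda^2)u\|\big),\qquad\mathsf G(\lambda)=\exp\Gamma_a\big((1+\lambda)^{k_b}\big).
\end{equation}
\end{theorem}

The third step, from \eqref{obs} to decay, is the abstract argument of \cite{LL21}, which relies on \cite{AL14,BD08}.

\section{Proofs}
\subsection{Preliminaries on the classes $C^\ell$}

A weight satisfies $\ell(r')\le\frac{r'}{r}\ell(r)$ for $r'\ge r>0$. Hence
\begin{equation}\label{ell}
\ell(r)\le r\quad(r\ge1),\qquad\ell(p+1)^{p+1}\le e(p+1)\,\ell(p)^p\quad(p\in\mathbb N).
\end{equation}
The class $C^\ell$ is the class $C^L$ of \cite[Section 8.4]{Ho} with $L_p=p\ell(p)$. It is a ring, stable under differentiation and under analytic changes of variables \cite[Proposition 8.4.1]{Ho}. On a closed box $\mathcal Q$ and for $A\ge1$, put
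\begin{equation}\label{alg}
\|f\|_{A}=\sum_\alpha\frac{\sup_{\mathcal Q}|\pa^\alpha f|}{\alpha!\,(A\ell(|\alpha|))^{|\alpha|}} .
\end{equation}
By Leibniz' formula and the monotonicity of $\ell$, this is a Banach algebra norm. If $f\in C^\ell$, then $\|f-f(x_0)\|_A$ is small when $\mathcal Q$ is a small box around $x_0$ and $A$ is large. Summing power series, we see that $1/f$ and $\sqrt f$ are $C^\ell$ wherever $f>0$.

Under \eqref{div}, the maps $\Gamma_a$ are increasing and form a group, and $\Gamma_a(r)\ge e^ar$ for $a\ge0$. Thus $C\,\Gamma_a(Cr)\le\Gamma_{a+2\log C}(r)$ for $C\ge1$. In particular, given $a\ge0$ and $C\ge1$, there is $a'$ such that
\begin{equation}\label{absorb}
Ce^{Cr}\big(e^{\Gamma_a(Cr)}\big)^C\le e^{\Gamma_{a'}(r)},\qquad r\ge1 .
\end{equation}

\subsection{A Carleman estimate for sums of squares of bounded operators}

Let $H$ be a Hilbert space, $I$ a bounded open interval, and $1\le N\le R$. Let $B_j,S_j$ ($0\le j\le q$) and $L_1,L_2$ be bounded operators on $H$, depending smoothly on $t\in I$. Assume that the $B_j$ are skew-adjoint, that the $S_j$ are selfadjoint, and that for all $i,j,t$,
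\begin{equation}\label{hypB}
\begin{gathered}
\|B_j\|+\|B_j'\|+\|[B_i,B_j]\|\le C_0R,\qquad\|L_1\|\le C_0,\qquad\|L_2\|\le C_0R,\\
\|S_j\|+\|S_j'\|+\|[B_i,S_j]\|+\|[S_i,S_j]\|\le C_0N .
\end{gathered}
\end{equation}
Set
\begin{equation}\label{Ptilde}
\widetilde P=(\pa_t+B_0+S_0)^2+\sum_{j=1}^q(B_j+S_j)^2+L_1\pa_t+L_2 .
\end{equation}

\begin{lemma}\label{l:carleman}
There is $\Lambda_0=\Lambda_0(C_0,q)\geq1$ with the following property. Let $\phi$ be a real quadratic polynomial, $\beta=\phi''$ and $\tau=-\phi'$. Suppose that $\tau_0\le\tau\le3\tau_0$ on $I$, and that
\[
\beta\ge\Lambda_0R,\qquad\tau_0\ge\Lambda_0N,\qquad\tau_0^2\ge\Lambda_0\beta .
\]
Then, with norms in $L^2(I;H)$,
\[
\|e^\phi w\|+\|e^\phi\pa_tw\|\le\|e^\phi\widetilde Pw\|\qquad\text{for all }w\in C_c^\infty(I;H).
\]
\end{lemma}

\begin{proof}
All constants depend only on $C_0$ and $q$. Put $v=e^\phi w$, $\bB_0=\pa_t+B_0$, $\bS_0=\tau+S_0$, and $\bB_j=B_j$, $\bS_j=S_j$ for $j\ge1$. The $\bB_j$ are formally skew-adjoint. In operator norm,
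\begin{gather*}
\bS_j=O(\tau_0),\qquad[\bB_i,\bB_j]=O(R),\qquad[\bS_i,\bS_j]=O(N),\\
[\bB_i,\bS_j]=-\beta\,\mathbf 1_{i=j=0}+O(N),\qquad V:=\sum_j\bS_j^2=\tau^2+O(\tau_0N).
\end{gather*}
Write $\|\bB v\|^2=\sum_j\|\bB_jv\|^2$ and $\cN^2=\beta(\|\bB v\|^2+\|\tau v\|^2)$. The hypotheses give
\begin{equation}\label{lot}
\|\bB v\|+\|\tau v\|+\beta\|v\|\le C\Lambda_0^{-1/2}\cN .
\end{equation}
Let $\mathcal S=\sum_j\bB_j^2+V$ and $\mathcal K=2\sum_j\bS_j\bB_j-2\beta$. We have $\sum_j(\bB_j+\bS_j)^2=\mathcal S+\mathcal K+O(\beta)$ and $e^\phi\pa_tw=(\bB_0-B_0+\tau)v$. Therefore, by \eqref{lot},
\begin{equation}\label{lot2}
\|e^\phi\widetilde Pw-(\mathcal S+\mathcal K)v\|+\|e^\phi w\|+\|e^\phi\pa_tw\|\le C\Lambda_0^{-1/2}\cN .
\end{equation}

We now compute $\re(\mathcal Sv,\mathcal Kv)$. Moving one factor $\bB_i$ to the right gives
\begin{align*}
2\re(\bB_i^2v,\bS_j\bB_jv)={}&-2\re(\bB_iv,[\bB_i,\bS_j]\bB_jv)-2\re(\bB_iv,\bS_j[\bB_i,\bB_j]v)\\
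&+(\bB_iv,[\bB_j,\bS_j]\bB_iv).
\end{align*}
The sum of these terms over $i,j$ is
\[
2\beta\|\bB_0v\|^2-\beta\|\bB v\|^2+O\big(N\|\bB v\|^2+\tau_0R\|\bB v\|\|v\|\big).
\]
Next, $2\re(Vv,\bS_j\bB_jv)=(v,[V,\bS_j]\bB_jv-[\bB_j,\bS_jV]v)$. The sum of these terms over $j$ is
\[
3\beta\|\tau v\|^2+O\big(\tau_0N\|\bB v\|\|v\|+(\beta\tau_0N+N\tau_0^2)\|v\|^2\big).
\]
Finally, $-2\beta(\mathcal Sv,v)=2\beta\|\bB v\|^2-2\beta\|\tau v\|^2+O(\beta\tau_0N\|v\|^2)$. Every remainder is $O(\cN^2/\Lambda_0)$. Adding the three contributions, we obtain for large $\Lambda_0$
\[
\|(\mathcal S+\mathcal K)v\|^2\ge2\re(\mathcal Sv,\mathcal Kv)\ge2(1-C/\Lambda_0)\cN^2\ge\cN^2 .
\]
Together with \eqref{lot2}, this proves the lemma.
\end{proof}

\subsection{From $C^\ell$ coefficients to bounded operators}

In this section and the next, we work in the setting of Proposition \ref{p:local}.

\paragraph{Normal form.} Let $\varrho=\sum_j(Y_jt)^2$, and define
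\[
\pa_t+Z_0=\varrho^{-1}\sum_j(Y_jt)Y_j,\qquad Z_j=\varrho^{-1/2}\big(Y_j-(Y_jt)(\pa_t+Z_0)\big)\quad(1\le j<q).
\]
The $Z_j$ are real $C^\ell$ vector fields which are tangential, that is, contain no $\pa_t$. Let $Z_q$ be multiplication by $\lambda\varrho^{-1/2}$. Comparing principal symbols gives
\begin{equation}\label{normal}
\varrho^{-1}P_\lambda=(\pa_t+Z_0)^2+\sum_{j=1}^qZ_j^2+c\,\pa_t+Z,
\end{equation}
where the function $c$ and the tangential field $Z$ are $C^\ell$ and independent of $\lambda$.

\paragraph{The filter.} Let $g$ be the Fourier transform of a smooth even probability density on $\R^n$ supported in $\{|y|\le1/8\}$. The entire function $g$ has no zero in the complex ball $\{|\xi|\le4\}$. For real $\xi$, we have $|g(\xi)|\le1$, and $g(\xi)\ge e^{-|\xi|}$ if $|\xi|\le1$. Moreover, the supremum of $|g|$ over real $|\xi|\ge1$ is less than $1$, and $\nabla g$ is bounded on strips around $\R^n$. So there are $c_0,\kappa\in(0,1)$ such that
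\begin{equation}\label{gsmall}
|g(\xi+\zeta)|\le e^{-c_0}\qquad\text{for }\xi\in\R^n,\ |\xi|\ge1,\ \zeta\in\mathbb C^n,\ \max_l|\zeta_l|\le\kappa .
\end{equation}
For an integer $N\ge1$, and a small $\eps\in(0,1)$ fixed below, set
\[
R=R(N)=N\ell(N)/\eps,\qquad G(\xi)=g(\xi/R)^N .
\]
The operator $G=G(D_y)$ is convolution with a probability density supported in $\{|y|\le N/R\}$, and $N/R\le\eps$.

Fix real cutoffs $\vartheta\in C_c^\infty(\{|\xi|<2\})$, with $0\le\vartheta\le1$ and $\vartheta=1$ on $\{|\xi|\le1\}$, and $\chi\in C_c^\infty(\Omega)$, with $\chi=1$ near $K$. For $f\in C^\ell(\Omega)$, define
\[
\widetilde f=\sum_{|\alpha|<N}\frac{\chi\,D_y^\alpha f}{\alpha!}\,m_\alpha(D_y),\qquad m_\alpha(\xi)=\vartheta(\xi/R)\frac{\pa^\alpha G(\xi)}{G(\xi)} .
\]
For a tangential field $Z=\sum_lf_l\pa_{y_l}$, define $\widetilde Z=\sum_l\widetilde f_l\,\pa_{y_l}$.

To measure these operators, put $\|p\|_R=\|p\|_\infty+R\|\nabla p\|_\infty$ for functions $p(\xi)$. We say that $\mathsf T=\int e^{iy\cdot\zeta}p(t,\zeta,D_y)\,d\zeta$ has \emph{size} $M$ if
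\[
\sup_t\int\langle\zeta\rangle\big(\|p(t,\zeta,\cdot)\|_R+\|\pa_tp(t,\zeta,\cdot)\|_\infty\big)\,d\zeta\le M .
\]
Then $\mathsf T^*=\int e^{-iy\cdot\zeta}\,\overline p(t,\zeta,D_y-\zeta)\,d\zeta$ also has size $M$. We have the identity
\[
[e^{iy\cdot\zeta}p(D),e^{iy\cdot\zeta'}p_1(D)]=e^{iy\cdot(\zeta+\zeta')}\big(p(D+\zeta')p_1(D)-p_1(D+\zeta)p(D)\big).
\]
Hence, for operators $\mathsf T,\mathsf T_1$ of sizes $M,M_1$ acting on $L^2(\R^n)$,
\begin{equation}\label{size}
\|\mathsf T\|+\|\pa_t\mathsf T\|\le2M,\qquad\|[\mathsf T,\mathsf T_1]\|\le2MM_1/R .
\end{equation}

\begin{lemma}\label{l:filter}
Let $f\in C^\ell(\Omega)$ and let $Z$ be a real tangential $C^\ell$ field. If $\eps$ is small enough, the following statements hold with $C$ independent of $N$.
\begin{enumerate}
\item For every smooth $v$ supported in $K$ and every $t$,
\[
\|G(fv)-\widetilde fGv\|_{L^2_y}\le Ce^{-c_0N}\|v\|_{L^2_y}.
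\]
\item The operator $\widetilde f$ has size $C$, $\widetilde Z$ has size $CR$, and $\widetilde Z+\widetilde Z^*$ has size $CN$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ell}, there is $C$ such that
\begin{equation}\label{coef}
\frac1{\alpha!}\|\chi D_y^\alpha f\|_{C^{n+3}}\le C^{|\alpha|+1}\ell(|\alpha|)^{|\alpha|}\qquad\text{for all }\alpha .
\end{equation}

1. Take $\eps$ so small that $\chi=1$ on the $\eps$-neighborhood of $K$. In the convolution integral for $G(fv)(y)$, expand $f(t,y')$ around $y'=y$ by Taylor's formula of order $N$. Since $|y-y'|\le N/R$, we get
\[
\Big\|G(fv)-\sum_{|\alpha|<N}\frac{\chi D_y^\alpha f}{\alpha!}(\pa^\alpha G)(D_y)v\Big\|\le C\Big(\frac{C\ell(N)N}{R}\Big)^N\|v\|=C(C\eps)^N\|v\| .
\]
For real $|\xi|\ge R$ and $|\alpha|\le N$, Cauchy's inequalities and \eqref{gsmall} give
\[
|\pa^\alpha G(\xi)|\le\alpha!\,(\kappa R)^{-|\alpha|}e^{-c_0N}\le\big(N/(\kappa R)\big)^{|\alpha|}e^{-c_0N}.
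\]
By \eqref{coef}, inserting the cutoff $\vartheta(D_y/R)$ in the sum above therefore costs at most $C\sum_{p\geq0}(C\eps)^pe^{-c_0N}\|v\|$. The first statement follows for small $\eps$.

2. Let $1\le|\alpha|\le N$, and let $\xi,\zeta$ be complex with $|\xi|\le3R$ and $|\zeta|\le|\alpha|R/N$. Since $\nabla g/g$ is bounded on the complex ball of radius $4$, we have $|G(\xi+\zeta)/G(\xi)|\le e^{C|\alpha|}$. Cauchy's inequalities give $|\pa^\alpha G(\xi)/G(\xi)|\le(CN/R)^{|\alpha|}$. Applying them once more, we find
\[
\|m_\alpha\|_R+R^{-1}\|\xi_lm_\alpha\|_R\le C(CN/R)^{|\alpha|}.
\]
Now use \eqref{coef} and the bound $\ell(p)^p\le p\,\ell(N)^{p-1}$ for $1\le p\le N$. The terms with $\alpha\ne0$ in $\widetilde f$ have total size at most
\[
\frac NR\sum_{p\ge1}C^{p+1}\eps^{p-1}\le\frac{CN}R .
\]
Likewise, those in $\widetilde Z$ have total size at most $CN$.

The term $\alpha=0$ has size $C$ in $\widetilde f$. In $\widetilde Z$, it equals $\sum_l\chi f_l\,p_l(D_y)$ with $p_l=i\xi_l\vartheta(\xi/R)$, and has size $CR$. Adding its adjoint produces $\sum_l[\chi f_l,p_l(D_y)]$. This has size $C$, because $\|p_l(\cdot+\zeta)-p_l\|_R\le C|\zeta|$.
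\end{proof}

We now fix $\eps$ so that Lemma \ref{l:filter} applies to $\varrho^{-1/2}$, $c$, $Z$, $Z_0,\dots,Z_{q-1}$ and $Z_0'=[\pa_t,Z_0]$. Assume that $\lambda\le N$. Then $\widetilde Z_q:=\lambda\,\widetilde{\varrho^{-1/2}}$ has size $CN$. For $0\le j\le q$, let $B_j$ and $S_j$ be the skew-adjoint and selfadjoint parts of $\widetilde Z_j$, and set
\[
L_1=\widetilde c,\qquad L_2=\widetilde Z+\widetilde{Z_0'}-[\pa_t,\widetilde Z_0].
\]
By Lemma \ref{l:filter} and \eqref{size}, the bounds \eqref{hypB} hold with $C_0$ independent of $N$ and $\lambda$.

Differential operators preserve the condition $\supp v\subset K$. We may therefore apply the first part of Lemma \ref{l:filter} once or twice to each term of \eqref{normal}. With $\widetilde P$ as in \eqref{Ptilde}, this gives
\begin{equation}\label{intertwine}
\|\widetilde PGv-G(\varrho^{-1}P_\lambda v)\|_{L^2(\R^{1+n})}\le CR^2e^{-c_0N}\|v\|_{H^2}.
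\end{equation}

\subsection{Crossing successive layers: proof of Proposition \ref{p:local}}

Write $\cE(R,t_0)=\|\Pi_R(v,\pa_tv)\|_{L^2(t<t_0)}$ and $\eta=c_0/20$.

\paragraph{One layer.} Let $\Lambda\geq\Lambda_0$ be a large constant, and set
\[
\beta=\Lambda R,\qquad\delta=\delta(N)=\sqrt{\eta N/\beta}=c_1\ell(N)^{-1/2},\qquad c_1=\sqrt{\eta\eps/\Lambda}.
\]
We choose $\Lambda$ so that $3\sqrt{\eta\Lambda}\ge\Lambda_0$ and $3c_1\le T'-T$. We claim that there is $N_*$ such that, whenever $N\ge\max(N_*,\lambda)$ and $t_0+3\delta\le T'$,
\begin{equation}\label{layer}
\cE(\eta R,t_0+\delta)\le\frac13\Big(e^{14\eta N}\big(\cE(R,t_0)+\|P_\lambda v\|_{L^2(t<T')}\big)+e^{-2\eta N}\|v\|_{H^2}\Big).
\end{equation}

On $I=(t_0-\delta,t_0+3\delta)$, take $\phi(t)=\frac\beta2(t_0+6\delta-t)^2$. Then $\tau_0\le\tau\le3\tau_0$ with $\tau_0=3\beta\delta$. We have $\tau_0\ge3\sqrt{\eta\Lambda}\,N$ and $\tau_0^2=9\eta N\beta$, so Lemma \ref{l:carleman} applies for large $N$. Furthermore,
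\[
\phi\le\tfrac{49}2\eta N\ \text{on }I,\qquad\phi\ge\tfrac{25}2\eta N\ \text{on }[t_0,t_0+\delta],\qquad\phi\le8\eta N\ \text{on }[t_0+2\delta,t_0+3\delta].
\]
Let $w=Gv$ and $W=(w,\pa_tw)$. Choose $\psi\in C_c^\infty(I)$ equal to $1$ on $[t_0,t_0+2\delta]$, with $|\psi^{(p)}|\le C\delta^{-p}$ for $p\le2$. Since $\delta^{-2}\le CR$, we have $\|[\widetilde P,\psi]w\|_{L^2_y}\le CR^2\|W\|_{L^2_y}$, and this commutator vanishes on $[t_0,t_0+2\delta]$. Lemma \ref{l:carleman}, applied to $\psi w$, yields
\[
\|W\|_{L^2(t_0<t<t_0+\delta)}\le CR^2\Big(e^{12\eta N}\big(\|\widetilde Pw\|_{L^2(I\times\R^n)}+\|W\|_{L^2(t<t_0)}\big)+e^{-4\eta N}\|v\|_{H^2}\Big).
\]
The properties of $g$ give
\[
\|W\|_{L^2(t<t_0)}\le\cE(R,t_0)+e^{-c_0N}\|v\|_{H^2},\qquad\cE(\eta R,t_0+\delta)\le e^{\eta N}\|W\|_{L^2(t<t_0+\delta)}.
\]
Combining these bounds with \eqref{intertwine} and $c_0=20\eta$, we get
\[
\cE(\eta R,t_0+\delta)\le CR^4\Big(e^{13\eta N}\big(\cE(R,t_0)+\|P_\lambda v\|_{L^2(t<T')}\big)+e^{-3\eta N}\|v\|_{H^2}\Big).
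\]
As $R\le N^2/\eps$, this proves \eqref{layer} for large $N$.

\paragraph{Iteration.} Fix $t_0<T$ with $K\subset\{t>t_0\}$, and fix an integer $\nu\ge1/\eta$. Take $\mu_0=N_*$ and $N'=\lceil\mu/c_0\rceil$. For all $r>0$,
\begin{equation}\label{theta}
\Theta(\nu r)-\Theta(r)\le\ell(r)^{-1/2}\log\nu .
\end{equation}
By \eqref{div}, there is thus a least integer $J$ such that $\sum_{i=1}^J\delta(\nu^iN')\ge T-t_0$. Set
\[
N_j=\nu^{J-j}N',\qquad R_j=R(N_j),\qquad t_{j+1}=t_j+\delta(N_j).
\]
Then $T\le t_J\le T+c_1$, so $t_j+3\delta(N_j)\le T'$ for $j<J$. Summing \eqref{theta} and using the minimality of $J$ gives
\[
\Theta(N_0)-\Theta(N')\le\big(1+(T-t_0)/c_1\big)\log\nu .
\]
Hence $N_0\le\Gamma_a(\mu)$, with $a$ independent of $\mu$.

Let $\mathcal D=\|v\|_{H^2}+e^{c_0N_0}\|P_\lambda v\|_{L^2(t<T')}$. We show by induction that
\[
\cE(R_j,t_j)\le e^{-c_0N_j}\mathcal D,\qquad0\le j\le J .
\]
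For $j=0$, the left-hand side vanishes. If the bound holds at rank $j<J$, then \eqref{layer} and $R_{j+1}\le\eta R_j$ give
\[
\cE(R_{j+1},t_{j+1})\le\tfrac13\big(2e^{-6\eta N_j}+e^{-2\eta N_j}\big)\mathcal D\le e^{-c_0N_{j+1}}\mathcal D .
\]
Since $R_J\ge\mu$, $c_0N_J\ge\mu$ and $t_J\ge T$, the case $j=J$ is the proposition. \qed

\subsection{From the local estimate to observation: proof of Theorem \ref{t:obs}}

The function $k(x)$ is upper semicontinuous. So $\M\setminus\omega_b$ has an open neighborhood $U$ on which the coefficients are $C^\ell$ and $k(x)\le k_b$. We use two consequences of the subelliptic estimates of Rothschild and Stein (see \cite[Theorem 17]{RS76}, and \cite{LL22} for the higher order versions). For smooth $u$ and $\psi\in C_c^\infty(U)$,
\begin{equation}\label{subell}
\|\psi u\|_{H^{1/k_b}}\le C_\psi\|u\|_{\cH^1},\qquad\|u\|_{H^2}\le C\|(1+\sL)^ku\| .
\end{equation}

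\paragraph{A tube around a horizontal curve.} Let $x_0\in\M\setminus\omega_b$. By the Chow--Rashevski theorem, a finite concatenation of integral curves of the $\pm X_i$ joins $x_0$ to $\omega_b$. Since $\M\setminus U\subset\omega_b$, we can stop this curve at a point $x_1\in U\cap\omega_b$ before it leaves $U$. Reversing and reparametrizing it, we find $\gamma_i\in C_c^\infty((1,2))$ such that the flow $\Phi_s$ of $\sum_i\gamma_i(s)X_i$, with $\Phi_0=\mathrm{Id}$, satisfies $\Phi_s(x_1)\in U$ for all $s$, and $\Phi_2(x_1)=x_0$.

Let $\iota$ be a smooth embedding of the closed ball $\{|y|\le3\}\subset\R^d$ into a small neighborhood of $x_1$, with $\iota(0)=x_1$. On $\mathcal Q=[-1,6]\times\{|y|\le3\}$, consider
\[
F(s,y)=\Phi_s(\iota(y)),\qquad\Psi(s,y)=(s,F(s,y))\in\R\times\M,\qquad t=s+|y|^2 .
\]
There are a compact set $\omega'\subset\omega_b$ and an open neighborhood $V$ of $x_0$ such that:
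\begin{enumerate}
\item[(i)] each $F(s,\cdot)$ is an embedding into $U$, with image in the interior of $\omega'$ if $s\le1$;
\item[(ii)] $\overline V\subset F(s,\{|y|<1/2\})$ for $2\le s\le5/2$;
\item[(iii)] the pullbacks $Y_0,Y_1,\dots,Y_m$ of $\pa_s,X_1,\dots,X_m$ by $\Psi$ satisfy $\sum_j(Y_jt)^2>0$ on $\mathcal Q$.
\end{enumerate}
Property (iii) holds because $Y_0+\sum_i\gamma_i(s)Y_i$ is the coordinate field $\pa_s$ on $\mathcal Q$, and $\pa_st=1$.

These three properties are stable under $C^1$ perturbations of $F$. We may therefore replace $F$ by an analytic map. To do so, embed $\M$ analytically in a Euclidean space, approximate $F$ by polynomials, and project back onto $\M$. The pullback $P_\lambda$ of $\pa_s^2-\sL+\lambda^2$ by $\Psi$ then satisfies the hypotheses of Proposition \ref{p:local} in the interior of $\mathcal Q$, in the coordinates $(t,y)$.

\paragraph{Estimate near $x_0$.} Take smooth cutoffs with $\chi_1(s)=0$ for $s\le0$, $\chi_1(s)=1$ for $s\ge1/2$, $\chi_2(t)=1$ for $t\le4$, and $\chi_2(t)=0$ for $t\ge5$. For $u\in C^\infty(\M)$, the function
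\[
v=\chi_1(s)\chi_2(t)\;u\circ F
\]
is supported in $K=\{s\ge0,\ t\le5\}$, a compact subset of the interior of $\mathcal Q$. On $\{t<4\}$, the function $P_\lambda v$ is the pullback by $\Psi$ of $\chi_1''u-\chi_1(\sL-\lambda^2)u$. By (i),
\[
\|P_\lambda v\|_{L^2(t<4)}\le C\mathcal O(u),\qquad\mathcal O(u):=\|\sqrt b\,u\|+\|(\sL-\lambda^2)u\| .
\]
By (ii), $\|u\|_{L^2(V)}\le C\|v\|_{L^2(t<3)}$. By \eqref{subell}, $\|(1-\Pi_\mu)v\|_{L^2}\le C\mu^{-1/k_b}\|u\|_{\cH^1}$. Proposition \ref{p:local}, with $T=3$ and $T'=4$, now gives
\begin{equation}\label{nearx0}
\|u\|_{L^2(V)}\le C\big(e^{\Gamma_a(\mu)}\mathcal O(u)+e^{-\mu}\|u\|_{H^2}+\mu^{-1/k_b}\|u\|_{\cH^1}\big),\qquad\mu\ge\max(\lambda,\mu_0).
\end{equation}

\paragraph{Conclusion.} Finitely many sets $V$ cover $\M\setminus\omega_b$. The complement of their union is a compact subset of $\omega_b$, on which $b$ is bounded below. So \eqref{nearx0} holds with $\|u\|$ on the left-hand side.

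Suppose first that $u$ is in the range of $\mathbf 1_{[0,\lambda^2+1]}(\sL)$. Then $u$ is smooth, and
\[
\|u\|_{\cH^1}\le2(1+\lambda)\|u\|,\qquad\|u\|_{H^2}\le C(1+\lambda)^{2k}\|u\| .
\]
Choose $\mu=C_1(1+\lambda)^{k_b}$, with $C_1$ large and independent of $\lambda$. The last two terms of \eqref{nearx0} are absorbed, and \eqref{obs} follows from \eqref{absorb}.

For general $u\in\cH^2$, write $u=u^-+u^+$ with $u^-=\mathbf 1_{[0,\lambda^2+1]}(\sL)u$. Then $\|u^+\|\le\|(\sL-\lambda^2)u\|$ and $\mathcal O(u^-)\le C\mathcal O(u)$. Hence \eqref{obs} holds after increasing $a$. \qed

\subsection{From observation to decay: end of the proofs}

\begin{proof}[Proof of Theorems \ref{t:decay}, \ref{t:res} and \ref{t:SP}]
We follow \cite[Section 2]{LL21}, and use only \eqref{obs}. Let $s\in\R$ with $|s|\ge1$, and let $f=(\sL-s^2+isb)u$. Taking the imaginary part of $(f,u)$ gives $\|\sqrt b\,u\|^2\le\|f\|\|u\|$. Also, $\|(\sL-s^2)u\|\le\|f\|+C|s|\|\sqrt b\,u\|$. By \eqref{obs} and Young's inequality,
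\begin{equation}\label{Pinv}
\|u\|\le Cs^2\,\mathsf G(|s|)^2\|f\| .
\end{equation}
Moreover, \eqref{obs} shows that no eigenfunction of $\sL$ satisfies $bu=0$.

Under this last condition, the following facts are proved in \cite[Lemmas 4.2--4.6]{AL14}, see also \cite[Section 2.4]{LL21}. We have $\Sp(\A)\cap i\R=\{0\}$. The restriction $\dot\A$ of $\A$ to the spectral complement of $\ker\A$ generates a contraction semigroup for the energy norm, and has no spectrum on $i\R$. For $|s|\ge1$, the resolvents of $\A$ and $\dot\A$ at $is$ are bounded by $C(1+|s|\,\|(\sL-s^2+isb)^{-1}\|)$. Together with \eqref{Pinv} and \eqref{absorb}, this proves Theorem \ref{t:res}.

The theorem of Batty and Duyckaerts \cite{BD08} states the following. Let $\mathcal B$ generate a bounded semigroup, with $\|(is-\mathcal B)^{-1}\|\le\mathsf M(|s|)$ on $\R$ for a continuous nondecreasing $\mathsf M$. Set $\mathsf M_{\log}(s)=\mathsf M(s)(\log(1+\mathsf M(s))+\log(1+s))$. Then, for each $j\geq1$, there is $c_j>0$ such that
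\[
\|e^{t\mathcal B}\mathcal B^{-j}\|=O\big(\mathsf M_{\log}^{-1}(c_jt)^{-j}\big)\qquad\text{as }t\to\infty .
\]
For $\mathcal B=\dot\A$, we can take $\mathsf M$ with $\mathsf M_{\log}(s)\le\exp\Gamma_{a'}(s^{k_b})$ for $s\ge1$, by \eqref{absorb}. For large $t$, it follows that
\[
\mathsf M_{\log}^{-1}(c_jt)\ge\Gamma_{-a'}\big(\log(c_jt)\big)^{1/k_b}\ge\Gamma_{-a'-1}\big(\log(t+2)\big)^{1/k_b}.
\]
This gives \eqref{rate}, since elements of $\ker\A$ have zero energy. Convergence to zero for all finite energy data follows by density.

For the Schr\"odinger equation, let $f=(is-\A_S)u$ with $s\in\R$. The real part of $(f,u)$ gives $\|\sqrt b\,u\|^2\le\|f\|\|u\|$. With $s_+=\max(s,0)$, we have
\[
\|(\sL-s_+)u\|\le\|(\sL-s)u\|\le\|f\|+C\|\sqrt b\,u\| .
\]
Thus $\|(is-\A_S)^{-1}\|\le C\,\mathsf G(\sqrt{|s|})^2$. For the plate equation, note that $\|(\sL-|s|)u\|\le\|(\sL^2-s^2)u\|$ for $|s|\ge1$. So the argument for waves applies to $\sL^2$, with $\mathsf G(\sqrt{|s|})$ in place of $\mathsf G(|s|)$. In both cases $k_b$ is replaced by $k_b/2$, which proves Theorem \ref{t:SP}.
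\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rough}]
It suffices to prove \eqref{obs} with $k$ in place of $k_b$. Choose a coordinate ball $B$ such that $\sL$ is elliptic on $\overline{3B}$, and a set $\Sigma\subset B$ of positive measure on which $b$ is bounded below by a positive constant. Let $f=(\sL-\lambda^2)u$ and $\mathcal C=(-3,3)\times3B$. Write $e^{\lambda s}u=U_0+U_1$, where $U_1\in H_0^1(\mathcal C)$ solves $(\pa_s^2-\sL)U_1=-e^{\lambda s}f$. Then $\|U_1\|_{L^2(\mathcal C)}\le Ce^{3\lambda}\|f\|$ and $(\pa_s^2-\sL)U_0=0$.

Solutions of divergence form elliptic equations with Lipschitz coefficients satisfy a H\"older interpolation inequality for the supremum norm, from any set of positive measure, with constants depending on that set only through its measure and its distance to the boundary \cite{LM18}. Combined with Chebyshev's inequality and interior bounds, it gives $\gamma\in(0,1)$ such that
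\[
\|U_0\|_{L^2((-1,1)\times B)}\le C\|U_0\|_{L^2((-1,1)\times\Sigma)}^\gamma\|U_0\|_{L^2(\mathcal C)}^{1-\gamma}.
\]
Hence $\|u\|_{L^2(B)}\le Ce^{C\lambda}\mathcal O(u)^\gamma(\|u\|+\|f\|)^{1-\gamma}$. We insert this in Theorem \ref{t:obs} for the damping $\mathbf 1_B$, and conclude by Young's inequality and \eqref{absorb}.
\end{proof}

\subsection{Undamped modes: proof of Theorem \ref{t:counter}}

Write $\nabla=(X,Y)$ and $\dive(W_1,W_2)=XW_1+YW_2$. We construct $\varphi$, a number $\rho_0>0$ and a small real symmetric matrix $Q$ of class $C^\ell$, with $\varphi$ and $Q$ supported in $\{|x|\le r_0\}$, such that
\begin{equation}\label{goal}
-\dive\big((\mathrm{Id}+Q)\nabla\varphi\big)=\rho_0\varphi .
\end{equation}
The fields $(X_1,X_2)=(\mathrm{Id}+Q)^{1/2}(X,Y)$ will then have the required properties. Below, $N_0$ is large, and $C,c$ do not depend on $N_0$ or $j$.

\paragraph{Parameters.} For $j\ge0$, set
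\[
N_j=2^jN_0,\qquad\delta_j=\ell(N_j)^{-1/2},\qquad\rho_j=\lceil N_j\ell(N_j)\rceil .
\]
Then
\[
N_j\le\rho_j\delta_j^2\le2N_j,\qquad\delta_j/\sqrt2\le\delta_{j+1}\le\delta_j,\qquad\rho_{j+1}\delta_{j+1}\le3\rho_j\delta_j,\qquad\rho_j\le2N_j^2 .
\]
Since the integral in \eqref{div} converges, $10\sum_j\delta_j<r_0$ for large $N_0$. Starting from $\xi_0=0$, define $x_j=\xi_j+10\delta_j$, and choose $\xi_{j+1}\in\rho_{j+1}^{-1}\Z$ with
\[
\delta_{j+1}\le x_j-\xi_{j+1}\le\tfrac32\delta_{j+1}.
\]
The sequence $x_j$ increases to a limit $x_\infty<r_0$. The intervals $J_j=\{|x-x_j|\le\delta_{j+1}/2\}$ are disjoint. Let $J_j^-$ and $J_j^+$ be the first and last quarters of $J_j$. Put
\[
\theta_j=\rho_j(z-\xi_jy),\qquad\tau_j(x)=Y\theta_j=\rho_j(x-\xi_j).
\]
The functions $\cos\theta_j$ and $\sin\theta_j$ are well defined on $(\R/2\pi\Z)^2$. On $J_j$, we have $\tau_j\ge\frac{19}2\rho_j\delta_j$ and $0<\tau_{j+1}\le6\rho_j\delta_j$.

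\paragraph{Exact modes.} The parabolic cylinder function $D_{-\nu}$ solves $D''=(\zeta^2/4+\nu-1/2)D$. We have $D_0=e^{-\zeta^2/4}$. For $\nu>0$ and $|\arg\zeta|\le\pi/4$, by \cite[Section 12.5]{DLMF},
\[
D_{-\nu}(\zeta)=\frac{\zeta^{-\nu}e^{-\zeta^2/4}}{\Gamma(\nu)}\int_0^\infty e^{-s-s^2/(2\zeta^2)}s^{\nu-1}\,ds,
\]
where $\Gamma(\nu)$ is Euler's function. Thus $D_{-\nu}(\zeta)=\zeta^{-\nu}e^{-\zeta^2/4}(1+O(|\zeta|^{-2}))$ in this sector, uniformly for $0\le\nu\le1/2$.

Let $\nu_j=\frac12(1-\rho_0/\rho_j)$. Let $f_j$ be the positive multiple of $D_{-\nu_j}(\sqrt{2\rho_j}(x-\xi_j))$ determined by $f_0=e^{-\rho_0x^2/2}$ and $f_{j+1}(x_j)=f_j(x_j)$. Then $-f_j''+\tau_j^2f_j=\rho_0f_j$, so that
\[
u_j=f_j\cos\theta_j\qquad\text{solves}\qquad-\dive\nabla u_j=\rho_0u_j .
\]
The asymptotic formula and Cauchy's inequalities show that, for complex $x$ with $|x-\xi_j|\ge\delta_j/4$ and $|\arg(x-\xi_j)|\le\pi/8$, we have $f_j(x)\ne0$ and
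\begin{equation}\label{logder}
f_j'/f_j=-\tau_j\,(1+O(1/N_j)).
\end{equation}
Consequently, $(\log(f_{j+1}/f_j))'\ge3\rho_j\delta_j$ on $J_j$. This derivative is also $O(\rho_j\delta_j)$ in the complex $\delta_{j+1}/8$-neighborhood of $J_j$. Integrating from $x_j$ gives $f_{j+1}/f_j\le e^{-N_j/2}$ on $J_j^-$, and $f_j/f_{j+1}\le e^{-N_j/2}$ on $J_j^+$. For a small $c>0$, it follows that
\begin{equation}\label{ratio}
|f_{j+1}/f_j|^{\pm1}\le e^{-N_j/4}\qquad\text{in the complex $c\delta_j$-neighborhood of }J_j^\mp .
\end{equation}

\paragraph{Gluing.} The series $\sum_p1/(p\sqrt{\ell(p)})$ converges. By \cite[Theorem 1.3.5]{Ho}, there is a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, whose derivative of order $p$ is bounded by $C^{p+1}p!\,\ell(p)^{p/2}$. Using affine rescalings of this function, define $\chi_j(x)$ to rise from $0$ to $1$ on $J_{j-1}^-$, to fall from $1$ to $0$ on $J_j^+$, and to be locally constant elsewhere. For $j=0$, we take $\chi_0=1$ to the left of $J_0^+$. On $\{x\ge0\}$, set
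\[
\varphi=\sum_{j\ge0}\chi_ju_j .
\]
Integrating \eqref{logder} gives, by induction, $f_j(x_j)\le e^{-40N_j}$, and then $f_{j+1}\le e^{-N_{j+1}}$ on $\supp\chi_{j+1}$. Each derivative of $\chi_ju_j$ costs at most a power of $N_j$. Hence $\varphi$ is smooth, and vanishes for $x\ge x_\infty$. It satisfies $-\dive\nabla\varphi=\rho_0\varphi$ when $x$ lies outside the intervals $J_j^\pm$, and there we set $Q=0$.

\paragraph{Correction of the metric.} Fix $J=J_j^\pm$ and write $N=N_j$. For $x\in J$, we have
\[
\varphi=f\cos\theta+\chi\hat f\cos\hat\theta,
\]
where $f\cos\theta$ is the dominant mode ($u_j$ on $J_j^-$, and $u_{j+1}$ on $J_j^+$), and hats refer to the other mode. Put $h=\hat f/f$, $p=f'/f$, $\hat p=\hat f'/\hat f$, $\tau=Y\theta$ and $\hat\tau=Y\hat\theta$. A direct computation gives
\[
-\dive\nabla\varphi-\rho_0\varphi=\dive(fW),\qquad W=\big(0,\ -h(2\chi'\hat p+\chi'')\hat\tau^{-1}\sin\hat\theta\big).
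\]
We also have $\nabla\varphi=f\mathbf g$ with $\mathbf g=\mathbf g_0+\mathbf g_1$, where
\[
\mathbf g_0=(p\cos\theta,\,-\tau\sin\theta),\qquad\mathbf g_1=h\big((\chi'+\chi\hat p)\cos\hat\theta,\,-\chi\hat\tau\sin\hat\theta\big).
\]
Let $\mathbf e_0=(p^{-1}\cos\theta,\,-\tau^{-1}\sin\theta)$, so that $\mathbf e_0\cdot\mathbf g_0=1$. We check below that $\mathbf e_0\cdot\mathbf g_1$ is small. Define
\[
\mathbf e=\frac{\mathbf e_0}{1+\mathbf e_0\cdot\mathbf g_1},\qquad Q=W\otimes\mathbf e+\mathbf e\otimes W-(W\cdot\mathbf g)\,\mathbf e\otimes\mathbf e .
\]
Since $\mathbf e\cdot\mathbf g=1$, we have $Q\mathbf g=W$, and \eqref{goal} holds for $x\in J$. The matrix $Q$ is real and symmetric. It vanishes to infinite order at the endpoints of $J$, because $\chi'$ and $\chi''$ do.

\paragraph{Regularity of $Q$.} We use the algebra norm \eqref{alg} on $J\times(\R/2\pi\Z)^2$. For $1\le n\le N$, we have $(\ell(N)/\ell(n))^n\le(N/n)^n\le N^n/n!$. For $n\ge N$, we have $\ell(N)/\ell(n)\le1$. Thus, for $0<\gamma\le1/2$,
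\begin{equation}\label{sums}
\sum_{n\ge0}\frac{(\gamma N\ell(N))^n}{n!\,\ell(n)^n}\le2e^{2\sqrt\gamma N},\qquad\sum_{n\ge0}\gamma^n\Big(\frac{\ell(N)}{\ell(n)}\Big)^{n/2}\le3e^{\gamma N}.
\end{equation}
The derivatives of order $n$ of the sines and cosines of $\theta$ and $\hat\theta$ are bounded by $(CN\ell(N))^n$. Those of $h$, $p^{\pm1}$, $\hat p$, $\tau^{\pm1}$, $\hat\tau^{\pm1}$, $\chi$, $\chi'$ and $\chi''$ are bounded by
\[
CM\,\big(C\sqrt{\ell(N)}\big)^n\,n!\,\ell(n)^{n/2},
\]
with $M=e^{-N/4}$ for $h$ and $M=N^2$ for the others. For the cutoffs, this follows from their construction and \eqref{ell}. For the remaining functions, it follows from \eqref{logder}, \eqref{ratio} and Cauchy's inequalities on discs of radius $c\delta_j$.

We apply \eqref{sums} with $\gamma=C/A$. We can then fix $A$, independently of $j$ and $N_0$, so that $\|h\|_A\le Ce^{-N/4+N/1000}$, while each of the other factors has norm at most $CN^2e^{N/1000}$. Every term of $\mathbf e_0\cdot\mathbf g_1$ and of $W$ contains the factor $h$. For large $N_0$, we deduce first that $\|\mathbf e_0\cdot\mathbf g_1\|_A\le1/2$, so that $\|(1+\mathbf e_0\cdot\mathbf g_1)^{-1}\|_A\le2$, and then that
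\[
\|Q\|_A\le e^{-N_j/8}.
\]
Extended by zero, these matrices are therefore summable for the norm $\|\cdot\|_A$. Their sum $Q$ is of class $C^\ell$, and its norm tends to $0$ as $N_0\to\infty$. Equation \eqref{goal} holds for $x\ge0$, including at $x=x_\infty$ by continuity.

The reflection $(x,y,z)\mapsto(-x,y,-z)$ preserves $Y$ and $u_0$, and changes $X$ into $-X$. Near $x=0$, we have $\varphi=u_0$ and $Q=0$. We extend $\varphi$ to $x\le0$ by this reflection, and extend $Q$ likewise, changing the sign of its off-diagonal entries. Both are supported in $\{|x|\le r_0\}$, so they are defined on $\M_H$, where they satisfy \eqref{goal}. The binomial series shows that $(\mathrm{Id}+Q)^{1/2}$ is of class $C^\ell$ and close to $\mathrm{Id}$ in the norm $\|\cdot\|_A$, hence in $C^\infty$.

Finally, if $b=0$ on $\{|x|\le r_0\}$, then $\cos(\sqrt{\rho_0}\,t)\varphi$, $e^{i\rho_0t}\varphi$ and $\cos(\rho_0t)\varphi$ solve \eqref{wave}, \eqref{schro} and \eqref{plate} respectively, with constant nonzero energy. \qed

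\end{document}
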